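\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\setlist[enumerate]{itemsep=0pt,topsep=3pt}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\tpi}{2\pi i}
\newcommand{\half}{\tfrac12}
\newcommand{\eps}{\varepsilon}
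\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Proof}{\noindent\textbf{Proof.} }
\newcommand{\Qed}{\hfill$\square$\medskip}

\begin{document}

\title{Poles of Jacobi characters and a mock modular Zhu theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the Jacobi characters of every quasi-lisse vertex operator superalgebra continue to single-valued meromorphic functions, which at nondegenerate level are sums of derivatives of meromorphic Jacobi forms. We then extend the theta decomposition of Zwegers and Dabholkar--Murthy--Zagier to any number of elliptic variables and any arrangement of torsion poles. Together these results give an analogue of Zhu's theorem for Heisenberg cosets: their characters are mock modular forms of higher depth at positive level, and false modular forms at negative level.
\end{abstract}

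\section{Introduction}

Zhu's theorem \cite{Zhu} derives the modularity of the characters of a vertex operator algebra from finiteness and semisimplicity assumptions, without computing any character. Many algebras outside its scope have characters built from mock or false theta functions. Examples are the level one algebras of type $\mathfrak{sl}(m|n)$ \cite{KW2,BF}, the singlet algebras \cite{BCR}, and the $\mathfrak{sl}_2$ parafermions at fractional level \cite{SW,BM}. In each case the modular behavior was read off from an explicit formula. The aim of this paper is to deduce it, in any rank, from a finiteness property of the algebra.

The mechanism is visible in Zhu reduction with a Jacobi variable. The coefficients of the reduction formulas have poles. Bringmann, Krauel, and Tuite \cite{BKT} showed that these create no poles in an $n$-point function if the functions with fewer insertions have none. For the quasi-lisse algebras of Arakawa and Kawasetsu \cite{AK}, the character itself may be singular at the same places. We show that these singularities are always poles, and that the poles control the failure of modularity of the Fourier coefficients.

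Let $V$ be a quasi-lisse vertex operator superalgebra, and let $\h\subset V_1$ be an $r$-dimensional space of commuting currents with integral charges (see Section \ref{sec:chars}). If the level of $\h$ is nondegenerate, an irreducible ordinary module decomposes as $M=\bigoplus_\mu F_\mu\otimes M^\mu$. Here $F_\mu$ is a Fock module for $\h$, and $M^\mu$ is a module for the commutant $K=V^0$. We write $\ch$ for supercharacters. The forms in the following theorem are components of vector-valued forms, and are defined in Section \ref{sec:mock}.

\begin{theorem}\label{thm:main}
Suppose that the level of $\h$ is positive definite.
\begin{enumerate}[label=\normalfont(\roman*)]
\item The functions $\eta^{-r}\ch K$ and $\eta^{-r}\ch M^0$ are mock modular forms of weight $-r/2$ and depth at most $r$.
\item For every $\mu$, we have $\eta^{-r}\ch M^\mu=f+\sum_i q^{a_i}G_2^{b_i}f_i$. Here the sum is finite, $a_i\in\Q$, $b_i\in\Z_{\ge0}$, $f$ is a form as in (i), and the $f_i$ are mock modular forms of depth at most $r-1$.
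\end{enumerate}
If the level is negative definite, the same statements hold with false modular forms in place of mock modular forms.
\end{theorem}

No semisimplicity assumption and no character formula is used. The result also holds for highest weight modules (Theorem \ref{thm:general}). In particular it covers the string functions of every simple affine vertex algebra at a nonzero admissible level.

The proof has two independent parts. The first is carried out in Sections \ref{sec:zhu} and \ref{sec:cross}. In a simplified form, Theorem \ref{thm:mero} reads as follows.

\begin{theorem}\label{thm:intro2}
The Jacobi character $\str_M e^{\tpi z(0)}q^{L(0)-\mathbf c/24}$ extends to a single-valued meromorphic function on $\h\times\HH$, with poles on torsion hyperplanes. Its translates under the Jacobi group span a finite-dimensional space. If the level is nondegenerate, it is a sum of $z$-derivatives of meromorphic Jacobi forms of weight $0$.
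\end{theorem}

Zhu reduction by itself gives a differential system whose solutions could branch around the poles. We exclude branching by arithmetic. Along each wall the character has integral Fourier coefficients, and the P\'olya--Carlson theorem forces their generating series to be rational functions. Integrality then survives the passage to the next chamber, so that the argument can be repeated.

The second part, in Section \ref{sec:theta}, concerns Jacobi forms alone. It can be paraphrased as follows (see Theorem \ref{thm:theta}).

\begin{theorem}\label{thm:intro3}
Let $\phi$ be a meromorphic Jacobi form of weight $k$ in $r$ elliptic variables, with poles of any order on any arrangement of torsion hyperplanes. The canonical Fourier coefficients of $\phi$ have weight $k-r/2$ and depth at most $r$. They are mock modular for positive definite index and false modular for negative definite index.
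\end{theorem}

The completions are obtained by pairing the principal value of $\phi$ with theta functions. Their holomorphic anomaly is the explicit sum of residues \eqref{eq:anomaly}. Section \ref{sec:apps} combines the two parts and gives examples. We treat characters rather than trace functions with arbitrary insertions, and we do not claim that the representations of the modular group which occur have finite image.

We close with the work nearest to ours. Jacobi invariance for strongly regular algebras is due to Krauel and Mason \cite{KM}. For quasi-lisse algebras without a Jacobi variable, see \cite{AK,SYZ}. Arakawa, van Ekeren, and Li \cite{AEL} treat one current. They obtain a holonomic system with regular singularities and, under a semisimplicity hypothesis, show that trace functions span its Jacobi invariant space of solutions. Section \ref{sec:zhu} is a several-variable version of that construction, and the new point in Theorem \ref{thm:intro2} is the absence of monodromy. Closed formulas of this shape were found for many Schur indices in \cite{PP}. For $r=1$, Theorem \ref{thm:intro3} goes back to \cite{Zw,DMZ,BF} in positive index and to \cite{BCR,BRZ,BN} in negative index. Particular families of higher rank are treated in \cite{BKMZ,CM}. Gaussian averaging over chambers is familiar in rank one from black hole counting \cite{MP}, and principal values are used to obtain modular integrals in \cite{LZ}.

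\section{Jacobi and mock modular forms}

\subsection{Basic definitions}\label{sec:defs}

We write $e(x):=e^{\tpi x}$, $q:=e(\tau)$, and $D_x:=\frac1{\tpi}\partial_x$, also for derivatives in the direction of a vector $x$. Let $L$ be a lattice of rank $r$ with a symmetric bilinear form $\la\cdot,\cdot\ra$, and put $Q(x):=\half\la x,x\ra$. For $X=(\lambda,\nu)\in L_\R^2$ and $\gamma=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$, define operators on functions on $L_\C\times\HH$ by
\begin{align*}
(T_X\phi)(z,\tau)&:=e\left(Q(\lambda)\tau+\la\lambda,z\ra+\half\la\lambda,\nu\ra\right)\phi(z+\lambda\tau+\nu,\tau),\\
(\phi|_k\gamma)(z,\tau)&:=(c\tau+d)^{-k}e\left(-\frac{cQ(z)}{c\tau+d}\right)\phi\left(\frac z{c\tau+d},\gamma\tau\right).
\end{align*}
With $\Omega((\lambda,\nu),(\lambda',\nu')):=\la\nu,\lambda'\ra-\la\lambda,\nu'\ra$, they satisfy
\begin{equation}\label{eq:heis}
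T_XT_Y=e\left(\half\Omega(X,Y)\right)T_{X+Y},\qquad (T_X\phi)|_k\gamma=T_{X\gamma}(\phi|_k\gamma).
\end{equation}

Let $\mathcal A\subset\Hom(L,\Z)\setminus\{0\}$ be finite. A \emph{wall} is a hypersurface $\alpha(z)=m\tau+n$ with $\alpha\in\mathcal A$ and $m,n\in\Z$. In the real coordinates $z=s\tau+u$, with $s,u\in L_\R$, it is given by $\alpha(s)=m$, $\alpha(u)=n$. The complement of the walls is therefore a product $\mathcal Y\times\HH$ with $\mathcal Y\subset L_\R^2$. The hyperplanes $\alpha(s)\in\Z$ cut $L_\R$ into open \emph{chambers}. The \emph{tube} $\mathcal T_C:=\{(z,\tau):\im z/\im\tau\in C\}$ over a chamber $C$ is convex and meets no wall.

Suppose that the form is nondegenerate and $\la L,L\ra\subset2\Z$. A \emph{meromorphic Jacobi form} of weight $k\in\Z$ and index $L$ is a meromorphic function $\phi$ on $L_\C\times\HH$, with values in a finite-dimensional space and with poles on the walls of some $\mathcal A$, such that:
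\begin{enumerate}[label=(J\arabic*)]
\item $T_X\phi=\phi$ for $X\in L^2$;
\item $\phi|_k\gamma=\rho(\gamma)\phi$ for a representation $\rho$ of a subgroup of finite index in $\SL_2(\Z)$;
\item for each $\gamma\in\SL_2(\Z)$ and each compact subset of $\mathcal Y$ there is a $B$ such that on this subset $(\phi|_k\gamma)(s\tau+u,\tau)=O(e^{B\im\tau})$ for $|\re\tau|\le1$, $\im\tau\ge1$.
\end{enumerate}
We may always replace $L$ by a sublattice of finite index. For $r=0$ we obtain weakly holomorphic vector-valued modular forms. For $\mu$ in the dual lattice $L^*$, the Fourier coefficient of $\phi$ in a chamber $C$ is
\begin{equation}\label{eq:coeff}
h^C_\mu(\phi):=q^{-Q(\mu)}\int_{L_\R/L}\phi(s\tau+u,\tau)\,e(-\la\mu,s\tau+u\ra)\,du\qquad(s\in C),
\end{equation}
where $du$ has total mass $1$. By Cauchy's theorem it does not depend on $s$.

\subsection{Some modular and elliptic functions}\label{sec:ell}

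We use the functions of \cite[Section 2]{BKT}, with their variable $\tpi w$ renamed $x$:
\[
P_1(x)=\frac1x-\sum_{k\ge1}G_k(\tau)x^{k-1},\qquad
\widetilde P_1(x,z)=\frac1x-\sum_{k\ge1}\widetilde G_k(z,\tau)x^{k-1},\qquad
P_{m+1}=\frac{(-1)^m}{m!}\partial_x^mP_1 .
\]
Their poles in $x$ lie on $\tpi(\Z\tau+\Z)$. Under $x\mapsto x+\tpi(m\tau+n)$, the function $P_1$ changes by $-m$ and $\widetilde P_1$ is multiplied by $e(-mz)$. The $G_k$ are Eisenstein series, and $G_2(\gamma\tau)=(c\tau+d)^2G_2(\tau)-c(c\tau+d)/\tpi$. Finally
\[
\widetilde G_k(z,\tau)=-\delta_{k,1}\frac{e(z)}{e(z)-1}-\frac{B_k}{k!}+\sum_{n\ge1}\frac{n^{k-1}}{(k-1)!}\left(\frac{e(z)q^n}{1-e(z)q^n}+(-1)^k\frac{e(-z)q^n}{1-e(-z)q^n}\right).
\]
This series shows the following.
\begin{enumerate}[label=(E\arabic*)]
\item $\widetilde G_k$ has at most simple poles on $z\in\Z\tau+\Z$ and no others.
\item $\widetilde G_k(s\tau+u,\tau)$ is bounded for $(s,u)$ in a compact subset of $\R^2\setminus\Z^2$, $|\re\tau|\le1$, $\im\tau\ge1$.
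\item If $s\in\frac1N\Z\setminus\Z$, then $\widetilde G_k(s\tau+u,\tau)$ is holomorphic in $(u,q^{1/N})$ for bounded $u\in\C$ and small $q$, including $q=0$.
\end{enumerate}

\subsection{Mock and false modular forms}\label{sec:mock}

Fix a sign $\eps$. Let $w$ range over the half-plane $\eps\im w<0$, and put
\[
t:=\tau-w,\qquad \widehat G_2:=G_2(\tau)-\frac1{\tpi t}.
\]
Then $\widehat G_2$ has weight $2$ under $(\tau,w)\mapsto(\gamma\tau,\gamma w)$. A \emph{unary theta series} of weight $\kappa\in\{\frac12,\frac32\}$ is a sum $\vartheta(w)=\sum_n n^{\kappa-1/2}e(-mn^2w)$ over a rational arithmetic progression, where $m\in\Q$ has sign $\eps$.

A \emph{completion} of depth $0$ is a weakly holomorphic vector-valued modular form in $\tau$. A completion of weight $k\in\half\Z$ and depth at most $d$ is a vector-valued holomorphic function $H$ of $\tau$, $w$, and a square root of $t\ne0$, with three properties.
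\begin{enumerate}[label=(\roman*)]
\item $H(\gamma\tau,\gamma w)=(c\tau+d)^k\rho(\gamma)H(\tau,w)$, for a finite-dimensional representation $\rho$ of a subgroup of finite index in the metaplectic group.
\item The limit $h(\tau)$ of $H$ as $w\to-i\eps\infty$ exists, using the principal value of $\sqrt{-i\eps t}$. It is holomorphic and grows at most exponentially.
\item Each component of $\partial_wH$ is a finite sum of terms $t^{\kappa-2}\,\vartheta(w)\,\widehat G_2^{\,a}\,H'$, where $\vartheta$ is a unary theta series of weight $\kappa$ and $H'$ is a component of a completion of depth at most $d-1$.
\end{enumerate}
A linear combination of components of $h$ is a \emph{mock modular form} of weight $k$ and depth at most $d$ if $\eps=1$, and a \emph{false modular form} if $\eps=-1$.

For $\eps=1$, the function $H(\tau,\overline\tau)$ is a real analytic modular completion. In depth one we recover the mixed mock modular forms of \cite{DMZ}, with the almost holomorphic coefficients that poles of higher order require \cite{BF}. The recursion in (iii), and the use of $w\in\HH$ for $\eps=-1$, follow \cite{BKM,BN,BKMN}.

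\section{Zhu reduction for quasi-lisse algebras}\label{sec:zhu}

\subsection{Jacobi characters}\label{sec:chars}

Let $V=\bigoplus_{n\in\frac12\Z_{\ge0}}V_n$ be a vertex operator superalgebra of central charge $\mathbf c$ with $V_0=\C\vac$. No relation between parity and weight is assumed. We suppose that $V$ is \emph{quasi-lisse}: it is finitely strongly generated, and the variety $X_V$ of the Poisson superalgebra $R_V=V/C_2(V)$ has finitely many symplectic leaves.

Let $\h=\Lambda\otimes\C\subset V_1$ be spanned by a lattice $\Lambda$ of even vectors with
\[
L(1)h=0,\qquad h(0)h'=0,\qquad h(1)h'=\la h,h'\ra\vac\qquad(h,h'\in\Lambda).
\]
Assume that each $h(0)$, $h\in\Lambda$, is semisimple on $V$ with integral eigenvalues. The form $\la\cdot,\cdot\ra$ is the \emph{level}, and the joint eigenvalues in $\Lambda^\vee:=\Hom(\Lambda,\Z)$ are the \emph{charges}.

We use Zhu's isomorphic structure $Y[a,x]=Y(e^{xL(0)}a,e^x-1)=\sum a[n]x^{-n-1}$, with Virasoro vector $\widetilde\omega=\omega-\frac{\mathbf c}{24}\vac$. Weights of vectors of $V$ refer to $L[0]$. A homogeneous vector is \emph{neutral} if it has charge $0$ and integral weight. Fix a finite set of homogeneous strong generators, let $A$ be the set of their nonzero charges, and define walls and chambers using $\mathcal A:=\{2\alpha:\alpha\in A\}$.

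Let $M$ be a parity-graded weak module on which $L(0)$ and $\h(0)$ are semisimple, with joint eigenvalues in one coset of $\half\Z\times\Lambda^\vee$. We say that $M$ is \emph{bounded on} a nonempty convex open set $O\subset\Lambda_\R$ if, for each $s\in O$, only finitely many eigenvalues of $L(0)+s(0)$, counted with multiplicity, have real part below any given bound. For such $M$ put
\[
Z_M(v):=\str_M o(v)e^{\tpi z(0)}q^{L(0)-\mathbf c/24},\qquad \ch M:=Z_M(\vac),
\]
where $o(v)$ is the mode preserving $L(0)$-eigenspaces.

The algebra $V$ and its irreducible ordinary modules are bounded on a neighborhood of $0$. Indeed, they are spanned by products of raising modes of the generators applied to a finite-dimensional space \cite{KL}. Each such mode raises $L(0)$ by at least $\half$ and changes the charge by a bounded amount.

\subsection{Zhu reduction}

Let $\xi\in(\Z/2\Z)^2$ be nonzero, and let $U\subset\h\times\HH$ be an open set meeting no wall. Consider a linear map $S$ from $V$ to holomorphic functions on $U$ which vanishes on odd vectors, and put $F_{a,b}(x):=S(Y[a,x]b)$. We call $S$ a \emph{block} of type $\xi$ if the following conditions hold.
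\begin{enumerate}[label=(B\arabic*)]
\item If $a$ has weight $\Delta$ and charge $\alpha\in A\cup\{0\}$, then $F_{a,b}$ is the Laurent expansion of a meromorphic function of $x$, with poles on $\tpi(\Z\tau+\Z)$, satisfying
\[
F_{a,b}(x+\tpi(m\tau+n))=(-1)^{2\Delta(m\xi_1+n\xi_2)}e(-m\alpha(z))F_{a,b}(x).
\]
\item The mean value $I(F):=\frac1{\tpi}\int_{x_0}^{x_0+\tpi}F\,dx$ satisfies $I(F_{h,b})=D_hS(b)$ for $h\in\h$, and $I(F_{\widetilde\omega,b})=D_\tau S(b)$.
\end{enumerate}

We rewrite (B1) as reduction formulas. If $a$ is not neutral, let $\kappa,\kappa'\in\{0,\half\}$ be congruent to $\Delta\xi_2,\Delta\xi_1$ modulo $\Z$. The function
\[
e^{\kappa x}\widetilde P_1(x,\alpha(z)+\kappa\tau+\kappa')=:\frac1x-\sum_{k\ge1}E_kx^{k-1}
\]
has the multipliers in (B1). Off the walls, a function with these multipliers is determined by its principal part. Hence (B1) says that for $N\ge1$
\begin{equation}\label{eq:red1}
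S(a[-N]b)=\sum_{m\ge0}(-1)^{m+1}\binom{m+N-1}{m}E_{m+N}\,S(a[m]b).
\end{equation}
If $a$ is neutral, then $F_{a,b}$ is elliptic, so $F_{a,b}=I(F_{a,b})+\sum_{m\ge1}S(a[m]b)P_{m+1}$. That is,
\begin{equation}\label{eq:red2}
S(a[0]b)=0,\qquad S(a[-N]b)=\delta_{N,1}I(F_{a,b})+\sum_{m\ge1}(-1)^{m+1}\binom{m+N-1}{m}G_{m+N}\,S(a[m]b).
\end{equation}
For neutral $a$ and $\varpi=m\tau+n$ it also follows that
\begin{equation}\label{eq:period}
\frac1{\tpi}\int_{x_0}^{x_0+\tpi\varpi}F_{a,b}\,dx=\varpi I(F_{a,b})+\frac m{\tpi}S(a[1]b).
\end{equation}

\begin{lemma}\label{lem:finite}
There are neutral homogeneous vectors $v_1=\vac,v_2,\dots,v_d$ with the following property. For every homogeneous $v$ and every $\xi$, all blocks of type $\xi$ satisfy one and the same relation $S(v)=\sum_ic_iS(v_i)$, where $c_i$ is a polynomial of degree at most $\wt v-\wt v_i$ in the functions $E_k$ and $G_k$.
\end{lemma}

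\Proof Let $G$ be the group generated by the torus $e^{\tpi\h(0)}$ and by $e^{\tpi L[0]}$. Let $\overline R$ be the even part of the quotient of $R_V$ by the ideal of the non-neutral generators. This ideal contains every non-neutral homogeneous element, so $\overline R$ is a finitely generated Poisson algebra with variety $X_V^G$.

The fixed points of $G$ in a leaf of $X_V$ form a smooth symplectic variety. By averaging over $G$, its tangent spaces are spanned by the Hamiltonian vector fields of neutral elements. Thus $X_V^G$ has finitely many leaves. By the theorem of Etingof and Schedler \cite{ES}, applied as in \cite{AK}, the space $\overline R/\{\overline R,\overline R\}$ is finite-dimensional. Choose the $v_i$ to span it.

The space $C_2(V)$ is spanned by the vectors $a[-N]b$ with $a$ a generator and $N\ge2$, as one sees by ordering monomials in the generators \cite{KL}. Hence an even homogeneous $v$ is a linear combination of $v_i$ and of vectors of three kinds, all of the weight of $v$:
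\begin{enumerate}[label=(\alph*)]
\item $a[-N]b$ with $a$ a generator and $N\ge2$;
\item $a[-1]b$ with $a$ a non-neutral generator;
\item $a[0]b$ with $a$ neutral.
\end{enumerate}
On these, \eqref{eq:red1} and \eqref{eq:red2} either give zero or lower the weight by at least $1$ at the cost of one factor $E_k$ or $G_k$. The lemma follows by induction on the weight. \Qed

Put $\mathbf S:=(S(v_1),\dots,S(v_d))$. By (B2) and \eqref{eq:red2}, the derivatives $D_hS(v_i)$ and $D_\tau S(v_i)$ are expressed through values of $S$ in weights at most $\wt v_i+1$ and $\wt v_i+2$, respectively. Lemma \ref{lem:finite} then gives a linear system
\begin{equation}\label{eq:system}
D_h\mathbf S=\mathbf A_h\mathbf S,\qquad D_\tau\mathbf S=\mathbf B\mathbf S,
\end{equation}
whose coefficients are polynomials in the $E_k$ and $G_k$.

\begin{lemma}\label{lem:system}
\begin{enumerate}[label=\normalfont(\roman*)]
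\item The germs of blocks of a given type at a point form a space of dimension at most $d$. They continue analytically, as blocks, along every path avoiding the walls.
\item Near a point lying on exactly one wall, with local equation $x=0$, the functions $S(v_i)$ are bounded by a power of $|x|^{-1}$ on sectors.
\item The functions $S(v_i)$ satisfy the estimate in {\rm(J3)}, locally on $\mathcal Y$.
\end{enumerate}
\end{lemma}

\Proof (i) A block is determined by $\mathbf S$. Solving \eqref{eq:system} along rays extends $\mathbf S$ holomorphically to any convex open set meeting no wall. Lemma \ref{lem:finite} extends $S$, and the conditions \eqref{eq:red1}, \eqref{eq:red2}, and (B2) persist by the identity theorem.

(ii) By (E1), the $(i,j)$ entry of $\mathbf A_h$ has a pole of order at most $\wt v_i+1-\wt v_j$. For $h$ transverse to the wall, the functions $x^{\wt v_i}S(v_i)$ therefore satisfy a system with a simple pole at $x=0$.

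(iii) At fixed $(s,u)$, the derivative of $\mathbf S$ in $\tau$ is $\tpi(\mathbf B+\mathbf A_s)\mathbf S$. The matrix is bounded by (E2), so Gronwall's inequality applies. \Qed

\begin{lemma}\label{lem:trace}
Let $M$ be bounded on $O$, and let $C$ be a chamber meeting $O$. Then $\ch M$ converges on $\mathcal T_C$, and it equals $S(\vac)$ for a block $S$ on $\mathcal T_C$.
\end{lemma}

\Proof Choose a rational $s\in C\cap O$ and write $z=s\tau+u$ with $u\in\h$. Apart from a fixed factor $q^{n_0}e(\lambda_0(z))$, each $Z_M(v)$ is a formal Laurent series in some $q^{1/N}$ whose coefficients are Laurent polynomials in the exponentials of $u$.

The reduction formulas of \cite[Section 3.2]{BKT}, and of \cite{MTZ} for odd vectors and half-integral weights, say that $Z_M$ satisfies \eqref{eq:red1}, \eqref{eq:red2}, and (B2) with $\xi=(0,1)$. They are proved by moving a mode of $a$ around the trace and dividing by $1-e(-\alpha(z))q^k$, where $k\in\Delta+\Z$. Apart from the zero mode of a neutral vector, this factor is invertible in our ring of series, since $2\alpha(s)\notin\Z$ for $\alpha\in A$. So the formulas hold there, and so does \eqref{eq:system}.

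At fixed $u$ we obtain $q\partial_q\mathbf S=(\mathbf B+\mathbf A_s)\mathbf S$. By (E3) the matrix is holomorphic in $(u,q^{1/N})$ at $q=0$. Formal solutions of such a system converge for small $q$, locally uniformly in $u$. Thus $Z_M$ is a block on an open subset of $\mathcal T_C$, and it extends to $\mathcal T_C$ by Lemma \ref{lem:system}. After division by $q^{n_0}e(\lambda_0(z))$, the function $S(\vac)$ is periodic under $z\mapsto z+\Lambda$ and $\tau\mapsto\tau+2$. Its Fourier series converges on the whole tube and is the series $\ch M$. \Qed

\subsection{The action of the Jacobi group}

\begin{lemma}\label{lem:action}
Let $S$ be a block, $\lambda\in\Lambda$, $\gamma\in\SL_2(\Z)$, and $j:=c\tau+d$. Then $S(v;z+\lambda,\tau)$ and
\begin{align*}
S^\lambda(v;z,\tau)&:=e(Q(\lambda)\tau+\la\lambda,z\ra)\,S\big(e^{\lambda[1]}v;z+\lambda\tau,\tau\big),\\
S^\gamma(v;z,\tau)&:=e(-cQ(z)/j)\,S\big(e^{-cz[1]}j^{-L[0]}v;z/j,\gamma\tau\big)
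\end{align*}
are blocks, the last one possibly of a different type.
\end{lemma}

\Proof The first assertion is clear. For $h,h'\in\h$ and $a$ of charge $\alpha$ we have
\[
e^{h[1]}Y[a,x]=e^{\alpha(h)x}Y[e^{h[1]}a,x]e^{h[1]},\quad e^{h[1]}h'=h'+\la h,h'\ra\vac,\quad e^{h[1]}\widetilde\omega=\widetilde\omega+h+Q(h)\vac .
\]
Let $a',b'$ be the images of $a,b$ under the operator inside $S$, and omit the scalar prefactors. The series in (B1) is then $e^{\alpha(\lambda)x}F_{a',b'}(x)$ for $S^\lambda$, and $e^{-c\alpha(z)x/j}F_{a',b'}(x/j)$ for $S^\gamma$. Modulo $\Z$ we have $1/j\equiv-c\gamma\tau$ and $\tau/j\equiv d\gamma\tau$. Hence both functions have the required multipliers, with $\xi$ transformed by $\gamma$ in the second case.

For $S^\lambda$, the mean values in (B2) are $(D_h+\la\lambda,h\ra)S(b')$ and $(D_\tau+D_\lambda+Q(\lambda))S(b')$. For $S^\gamma$, formula \eqref{eq:period} with $\varpi=1/j$ gives
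\begin{gather*}
j^{-1}(D_h-c\la z,h\ra)S(b')-\frac c{\tpi}S(h[1]b'),\\
j^{-2}(D_\tau-cD_z+c^2Q(z))S(b')-\frac c{\tpi j}S\big((L[0]-cz[1])b'\big).
\end{gather*}
Here the derivatives act on the arguments of $S$, with $b'$ held fixed. By the chain rule and the identity $e^{-cz[1]}L[0]=(L[0]-cz[1])e^{-cz[1]}$, these four expressions are the derivatives required by (B2). \Qed

\section{Meromorphic continuation of characters}\label{sec:cross}

\subsection{Crossing a wall}

Fix $n_0\in\C$ and $\lambda_0\in\h^*$. A function on a tube is \emph{integral} if, for some $N$, it has an expansion
\[
q^{n_0}e(\lambda_0(z))\sum_{n\in\frac1N\Z,\ \lambda\in\Lambda^\vee}c(n,\lambda)\,q^ne(\lambda(z)),\qquad c(n,\lambda)\in\Z .
\]
We use the P\'olya--Carlson theorem \cite{Car}: a power series with integer coefficients which converges in the unit disc, and continues analytically across some arc of its boundary, is a rational function.

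\begin{proposition}\label{prop:cross}
Let $S$ be a block on $\mathcal T_C$ such that $Z=S(\vac)$ is integral, and let $C'$ be a chamber sharing a facet with $C$. The continuation of $Z$ into $\mathcal T_{C'}$ across this facet does not depend on the crossing point, and it is integral.
\end{proposition}

\Proof Divide $Z$ by $q^{n_0}e(\lambda_0(z))$. Let $s$ be a rational point in the relative interior of the facet. Let $\beta\in\Lambda^\vee$ be the primitive functional which is constant on the facet and larger on $C$, and choose $\nu\in\Lambda$ with $\beta(\nu)=1$. Write
\[
z=s\tau+u'+p\nu,\qquad u'\in\Lambda_\R\cap\ker\beta,\quad p\in\C .
\]
Every $\alpha\in\mathcal A$ with $\alpha(s)\in\Z$ is a multiple of $\beta$. Hence, for bounded $p$ and large $\im\tau$, the walls are met exactly when $p$ lies in a set $\mathcal E$ of rational numbers of bounded denominator. The region $\im p>0$ lies in $\mathcal T_C$, and $\im p<0$ lies in $\mathcal T_{C'}$. Enlarge $N$ so that $Ns\in\Lambda$ and $\mathcal E\subset\frac1N\Z$.

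By Lemma \ref{lem:system}, $Z$ continues along every path in $\C\setminus\mathcal E$, for all $u'$ and all sufficiently large $\im\tau$. It stays periodic in $u'$ and under $\tau\mapsto\tau+N$. So each of its Fourier coefficients with respect to $(u',\tau)$ is a function of $p$ which continues along every such path.

For $\im p>0$, such a coefficient is a Laurent series $g(y)$ in $y=e(p)$ whose coefficients are among the integers $c(n,\lambda)$. It converges for $0<|y|<1$. Convergence at small $y$ and integrality show that it has only finitely many negative powers. By the P\'olya--Carlson theorem $g$ is rational, and its poles in $\C$ lie at $0$ and at $N$th roots of unity. Therefore
\[
g(y)=\frac{P(y)}{y^a(1-y^N)^b},\qquad P\in\Z[y].
\]
Every continuation of this coefficient equals $g(e(p))$, and the expansion of $g$ in $|y|>1$ has integer coefficients. Thus the continuation of $Z$ to $\im p<0$ is independent of the path. It is periodic in $u'$, $p$, and $\tau$, with integral Fourier coefficients, and so it is integral on $\mathcal T_{C'}$.

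Finally, any crossing of the facet can be moved, keeping its real coordinate $u$ fixed, to a crossing at the point $s$ with $\im\tau$ large. It is then one of the paths just considered. \Qed

\subsection{Characters as Jacobi forms}

\begin{theorem}\label{thm:mero}
Let $M$ be bounded on $O$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item There is a meromorphic function $Z$ on $\h\times\HH$, with poles only on the walls, whose Fourier expansion in every chamber meeting $O$ is $\ch M$.
\item The translates of $Z$ under the operators $T_X$, $X\in\Lambda^2$, and $|_0\gamma$, $\gamma\in\SL_2(\Z)$, span a finite-dimensional space. The level is rational on $\Lambda$.
\item If the level is nondegenerate, then $Z=\sum_I\partial_z^I\phi_I$. Here the sum over multi-indices is finite, and the $\phi_I$ are linear combinations of the components of a meromorphic Jacobi form of weight $0$ whose index is a sublattice $L\subset\Lambda$ of finite index.
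\end{enumerate}
\end{theorem}

\Proof (i) Start with the block of Lemma \ref{lem:trace} on one tube. Its vacuum component is integral. Choose $u_0\in\Lambda_\R$ with $\alpha(u_0)\notin\Z$ for all $\alpha\in\mathcal A$. The set $\Lambda_\R\times\{u_0\}\times\HH$ is contractible, avoids the walls, and meets every tube. Continuation inside it defines a block on each $\mathcal T_C$, with vacuum component $Z_C$.

By Proposition \ref{prop:cross} and induction along a chain of adjacent chambers, every $Z_C$ is integral, and every crossing of a facet carries $Z_C$ to $Z_{C'}$. A loop in $\mathcal Y$ can be perturbed so that its $s$-coordinate passes between chambers only through the interiors of facets. Hence the $Z_C$ define a single-valued holomorphic function $Z$ off the walls.

By Lemma \ref{lem:system}(ii), $Z$ is meromorphic at the points lying on exactly one wall. The remaining points of the walls have codimension two, so $Z$ is meromorphic everywhere. If a facet meets $O$, take the point $s$ of the previous proof in $O$. Then each $g$ is a Laurent polynomial, and the expansion does not change on crossing. Since $O$ is convex, this proves (i).

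(ii) By Lemmas \ref{lem:action} and \ref{lem:system}, the germ of each translate at a fixed point off the walls is the vacuum component of a block of one of three types. So the translates span a space $W$ of dimension at most $3d$. Its elements satisfy (J3). For $M=V$ we have $W\ne0$. Taking determinants in $T_XT_Y=e(\Omega(X,Y))T_YT_X$ shows that the level is rational.

(iii) Choose $L\subset\Lambda$ with $\la L,L\ra\subset2\Z$. By \eqref{eq:heis}, $X\mapsto T_X$ is a representation of $L^2$ on $W$, and $\SL_2(\Z)$ permutes its finitely many characters. A character fixed by a subgroup of finite index has finite order. After shrinking $L$, we may therefore write $T_X=e^{n(X)}$ on $W$, where the $n(X)$ are commuting nilpotent operators depending linearly on $X$.

Let $\mathcal D_X$ be the derivative of $T_{yX}$ at $y=0$. It is a first order differential operator in $z$ with polynomial coefficients, and
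\[
\mathcal D_{(0,\nu)}=\partial_\nu,\qquad T_Y\mathcal D_XT_Y^{-1}=\mathcal D_X+\tpi\,\Omega(Y,X).
\]
Choose a basis $X_i$ of $L_\R^2$ consisting of vectors $(\lambda,0)$ and $(0,\nu)$. Since $\Omega$ is nondegenerate, there are unique $n_i\in\End W$ with $n(Y)=\tpi\sum_i\Omega(Y,X_i)n_i$.

On linear maps $f$ from $W$ to meromorphic functions, define the nilpotent operator $\mathcal Nf:=\sum_i\mathcal D_{X_i}\circ f\circ n_i$. Let $\iota$ be the inclusion of $W$, and put $\Pi:=e^{-\mathcal N}\iota$. For $Y\in L^2$,
\[
T_Y\circ\Pi=e^{-\mathcal N}\big(\iota\circ e^{n(Y)}e^{-n(Y)}\big)=\Pi .
\]
By \eqref{eq:heis} and the invariance of $\Omega$, the map $\Pi$ is also $\SL_2(\Z)$-equivariant. Condition (J3) is preserved by the $\mathcal D_X$, by Cauchy's estimates. Thus $\Pi$, viewed as a $W^*$-valued function, is a meromorphic Jacobi form of weight $0$.

The function $Z$ is an eigenvector of each $T_{(0,\nu)}$, so $n(0,\nu)Z=0$. This means that $n_iZ=0$ whenever $X_i$ has the form $(\lambda,0)$. Evaluating $\iota=e^{\mathcal N}\Pi$ at $Z$, only the operators $\partial_\nu$ survive, which is the assertion. \Qed

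\section{Theta decomposition in higher rank}\label{sec:theta}

In this section $L$ is definite of sign $\eps$, and $\phi$ is a meromorphic Jacobi form of weight $k$ and index $L$. We write $x=s\tau+u$ for its elliptic variable.

\subsection{Principal values}

A meromorphic function $g$ has a canonical extension $[g]$ to a distribution, its principal value \cite{HL,Bj}. We use the following standard properties. The map $g\mapsto[g]$ is local and additive. It commutes with biholomorphic maps, with multiplication by holomorphic functions, and with holomorphic derivatives. For a monomial in the coordinates, it is the tensor product of the distributions $[x^{-j-1}]=\frac{(-1)^j}{j!}\partial_x^j\frac1x$.

We apply this to $\phi$ for each $\tau$, and regard $[\phi]$ as a generalized function of $(s,u)$. Center the coordinates $(s,u)$ at a given point. Near this point $\phi=f(x,\tau)/\prod_i\alpha_i(x)$, with $f$ holomorphic and the $\alpha_i$ real linear forms. By partial fractions, $\phi$ is locally a finite sum of terms
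\begin{equation}\label{eq:local}
f(x,\tau)\,x_1^{-m_1}\cdots x_r^{-m_r},
\end{equation}
each written in its own real linear coordinates. Additive local identities need only be checked on these terms.

With $t=\tau-w$ as before, put
\[
\bar x:=sw+u,\qquad \partial_x:=t^{-1}(\partial_s-w\partial_u),\qquad \partial_{\bar x}:=t^{-1}(\tau\partial_u-\partial_s).
\]
These have their usual meaning when $w=\overline\tau$.

\begin{lemma}\label{lem:pv}
We have $[\phi]=\sum_{\ell\ge0}(\tau-\overline\tau)^{-\ell}\Phi_\ell$, a finite sum, where the distributions $\Phi_\ell$ depend holomorphically on $\tau$. The distribution $\Phi_0$ is integration against $\phi$, first in $u$ and then in $s$.

Locally, each $\Phi_\ell$ is a sum of smooth multiples of tensor products of the one-variable distributions $1$, $\partial_u^a(1/x)$, and $\delta^{(a)}(u)\delta^{(b)}(s)$. In each product, the sum of $b+1$ over the factors of the last kind is at most $\ell$.
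\end{lemma}

\Proof In one variable, with $w=\overline\tau$, we have $\partial_x=\partial_u-\partial_{\bar x}$ and
\begin{equation}\label{eq:dbar}
\partial_{\bar x}\frac1x=\frac{\tpi}t\,\delta(s)\delta(u).
\end{equation}
Expand $[x^{-j-1}]=\frac{(-1)^j}{j!}(\partial_u-\partial_{\bar x})^j\frac1x$. The term without $\partial_{\bar x}$ is the iterated integral, as one sees by integrating by parts in $u$. The term with $\partial_{\bar x}^\ell$, $\ell\ge1$, is $t^{-\ell}$ times derivatives of $\delta(s)\delta(u)$ of order at most $\ell-1$ in $s$, with coefficients polynomial in $\tau$.

Tensor products give the claim for \eqref{eq:local}. An expansion in powers of $(\tau-\overline\tau)^{-1}$ with holomorphic coefficients is unique, so the local expansions glue. By (J1) they have bounded length. \Qed

Define $[\phi]_w:=\sum_\ell t^{-\ell}\Phi_\ell$. An identity which is holomorphic in $\tau$, rational in $w$, and true for $w=\overline\tau$ is true for all $w\ne\tau$. In particular $[\phi]_w$ obeys the transformation laws of $\phi$, with $\gamma$ acting on both $\tau$ and $w$.

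For a wall $\mathcal W$, choose real affine coordinates in which it is $s_1=u_1=0$, and expand $\phi=\sum_j\phi_j(x')x_1^{-j-1}$. Put
\[
R_{\mathcal W}:=\frac{\tpi}t\sum_{j\ge0}\frac{(-1)^j}{j!}\,\partial_{x_1}^j\big(\delta(s_1)\delta(u_1)[\phi_j]_w\big).
\]
Since principal values commute with holomorphic derivatives, this does not depend on the choice of the remaining coordinates $x'$.

\begin{lemma}\label{lem:res}
Let $v\in L_\R$. Writing $v_1$ and $s_1$ for the first coordinates attached to each wall, we have
\[
(v\cdot\partial_{\bar x})[\phi]_w=\sum_{\mathcal W}v_1R_{\mathcal W},\qquad \partial_w[\phi]_w=\sum_{\mathcal W}s_1R_{\mathcal W}.
\]
\end{lemma}

\Proof We may take $w=\overline\tau$. For a term \eqref{eq:local}, the first formula follows from \eqref{eq:dbar} and the product rule. In centered coordinates, $[\phi]=f(x,\tau)[1/\prod\alpha_i](x)$ depends on $\overline\tau$ only through $\bar x=s\overline\tau+u$. So $\partial_{\overline\tau}[\phi]=\sum_is_i\partial_{\bar x_i}[\phi]$, and the second formula follows from the first. \Qed

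\subsection{The completion}

Let $ds$ be the Euclidean measure of $\eps\la\cdot,\cdot\ra$. For $\mu\in L^*$ define
\begin{equation}\label{eq:H}
H_\mu(\phi):=\int_{L_\R}\int_{L_\R/L}[\phi]_w\,\mathcal K\,du\,ds,\qquad
\mathcal K:=q^{-Q(\mu)}e(-\la\mu,x\ra)\cdot(-i\eps t)^{r/2}e\big(tQ(s+\mu)\big).
\end{equation}
The integrand is the product of $e(Q(s)\tau)[\phi]_w$ and $(-i\eps t)^{r/2}e(-wQ(s+\mu)-\la\mu,u\ra)$. By (J1), the first factor is multiplied by $e(-\la\lambda,u\ra)$ under $s\mapsto s+\lambda$, $\lambda\in L$. The second is a Gaussian in $s$ when $\eps\im w<0$. Hence \eqref{eq:H} converges and is holomorphic in $\tau$ and $w$. It is unchanged if $L$ is replaced by a sublattice of finite index.

Let $\kappa_C(\mu)$ be the normalized solid angle of the chamber $C$ at the point $-\mu$. It is zero unless $-\mu\in\overline C$. The \emph{canonical Fourier coefficient} of $\phi$ is
\[
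h_\mu(\phi):=\sum_C\kappa_C(\mu)\,h_\mu^C(\phi).
\]

\begin{proposition}\label{prop:modular}
The function $H_\mu(\phi)$ transforms with weight $k-r/2$, and it tends to $h_\mu(\phi)$ as $w\to-i\eps\infty$.
\end{proposition}

\Proof For $X=(s,u)$, put
\begin{align*}
\widetilde\phi(X;\tau,w)&:=e\big(Q(s)\tau+\half\la s,u\ra\big)[\phi]_w,\\
\widetilde\theta_\mu(X;w)&:=e\big(-\half\la s,u\ra\big)\sum_{\lambda\in\mu+L}e\big(-wQ(s+\lambda)-\la\lambda,u\ra\big).
\end{align*}
Folding the integral over $s$ gives $H_\mu=(-i\eps t)^{r/2}\int_{(L_\R/L)^2}\widetilde\phi\,\widetilde\theta_\mu$.

Off the walls $\widetilde\phi=(T_X\phi)(0,\tau)$. So \eqref{eq:heis} yields $\widetilde\phi(X;\gamma\tau,\gamma w)=(c\tau+d)^k\rho(\gamma)\widetilde\phi(X\gamma;\tau,w)$. The function $\widetilde\theta_\mu$ arises in the same way from the Jacobi theta function of $\mu+L$ for the form $-Q$. On a congruence subgroup it therefore satisfies the analogous law with the factor $(cw+d)^{r/2}$ and a theta multiplier. The map $X\mapsto X\gamma$ preserves the torus and its measure, and $\gamma\tau-\gamma w=t/((c\tau+d)(cw+d))$. The factors $cw+d$ cancel, leaving weight $k-r/2$.

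As $w\to-i\eps\infty$, the second factor of $\mathcal K$ is a Gaussian of mass $1$ and width $|t|^{-1/2}$ centered at $s=-\mu$. The region outside a neighborhood of $s=-\mu$ contributes $o(1)$. The contribution of $\Phi_0$ is the Gaussian average of the piecewise constant function \eqref{eq:coeff} of $s$, which tends to $h_\mu(\phi)$.

For $\ell\ge1$ we use the local description in Lemma \ref{lem:pv}. After integration in $u$ against a test function, a factor $\partial_u^a(1/x)$ gives a bounded function of $s$. A factor $\delta^{(b)}(s)$ costs at most $|t|^{(b+1)/2}$. Hence $t^{-\ell}\Phi_\ell$ contributes $O(|t|^{-\ell/2})$. \Qed

\subsection{Residues and the holomorphic anomaly}

Let $\mathcal W$ be a wall defined by $\alpha\in\mathcal A$. Put $L':=L\cap\ker\alpha$, choose $0\neq\nu\in L$ orthogonal to $L'$, and let $m:=Q(\nu)$. We replace $L$ by $\Z\nu\oplus L'$ and write $x=x_1\nu+x'$. The wall is $x_1=s_0\tau+u_0$ with $s_0,u_0\in\Q$. Define
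\[
\phi_{\mathcal W}(x):=e\big(ms_0^2\tau+2ms_0x_1\big)\,\phi\big(x+(s_0\tau+u_0)\nu\big),\qquad
\mu+s_0\nu=:n\nu+\mu',\quad \mu'\in L'^*.
\]

\begin{lemma}\label{lem:laurent}
The coefficient of $x_1^j$ in the Laurent expansion of $\exp\big((\tpi)^2mG_2x_1^2\big)\phi_{\mathcal W}$ is a meromorphic Jacobi form of weight $k+j$ and index $L'$.
\end{lemma}

\Proof Up to a constant, $\phi_{\mathcal W}=T_{X_0}\phi$ with $X_0=(s_0\nu,u_0\nu)$. As $X_0$ is rational and orthogonal to $L'$, relation \eqref{eq:heis} gives (J1) for $L'$ and (J2) on a smaller subgroup. The transformation law of $G_2$ cancels the factor $e(cmx_1^2/(c\tau+d))$ in (J2). The poles of the coefficients lie on the intersections of $\mathcal W$ with other walls. Finally, (J3) follows from Cauchy's formula on a fixed small loop in the $(s_1,u_1)$-plane. \Qed

\begin{proposition}\label{prop:anomaly}
We have
\begin{equation}\label{eq:anomaly}
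\partial_wH_\mu(\phi)=\frac{\pi i}t\sum_{\mathcal W}\sqrt{-2imt}\;e\big(-u_0\la\mu,\nu\ra-mn^2w\big)\,
H_{\mu'}\left(\Res_{x_1=0}\Big(\frac{x_1}t-n\Big)e\Big(\frac{mx_1^2}t\Big)\phi_{\mathcal W}\right).
\end{equation}
For each direction of walls, the sum runs over $s_0$ and over $u_0$ modulo $1$. The operator $H_{\mu'}$ treats powers of $t^{-1}$ as constants.
\end{proposition}

\Proof The first factor of $\mathcal K$ is annihilated by $\partial_w$ and $\partial_{\bar x}$. The second is a Gaussian, and direct differentiation gives $\partial_w\mathcal K=-\frac1{4\pi i}\Delta_{\bar x}\mathcal K$, where $\Delta_{\bar x}$ is the Laplacian of $\la\cdot,\cdot\ra$ in $\bar x$. Differentiate \eqref{eq:H}, integrate by parts once, and use Lemma \ref{lem:res}. We find
\[
\partial_wH_\mu(\phi)=\sum_{\mathcal W}\iint R_{\mathcal W}\left((s_1-s_0)\mathcal K+\frac1{8\pi im}\partial_{\bar x_1}\mathcal K\right)du\,ds .
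\]
The contribution of each direction may be computed with its own lattice $\Z\nu\oplus L'$.

Translating $(s,u)$ by $(s_0\nu,u_0\nu)$ replaces $\phi$ by $\phi_{\mathcal W}$ and $\mu$ by $n\nu+\mu'$, and it produces the factor $e(-u_0\la\mu,\nu\ra)$. So we may assume $s_0=u_0=0$. Then $\partial_{\bar x_1}\mathcal K=-4\pi im(s_1+n)\mathcal K$, and the expression in parentheses is $\half(s_1-n)\mathcal K$.

By its definition, $R_{\mathcal W}$ sets $\bar x_1=0$, that is $s_1=x_1/t$, and takes $\tpi/t$ times the residue in $x_1$ against $\phi_{\mathcal W}$. On $\bar x_1=0$ the part of $\mathcal K$ in the direction $\nu$, including the normalization $\sqrt{|2m|}$ of $ds$, equals
\[
\sqrt{-2imt}\;e\big(-mn^2\tau-2mnx_1+tm(s_1+n)^2\big)=\sqrt{-2imt}\;e\Big(\frac{mx_1^2}t-mn^2w\Big).
\]
The remaining part of $\mathcal K$ is the kernel defining $H_{\mu'}$. \Qed

\begin{theorem}\label{thm:theta}
Let $\phi$ be a meromorphic Jacobi form of weight $k$ and definite index $L$ of rank $r$, and let $\mu\in L^*$.
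\begin{enumerate}[label=\normalfont(\roman*)]
\item The function $H_\mu(\phi)$ is a completion of $h_\mu(\phi)$ of weight $k-r/2$ and depth at most $r$.
\item For every chamber $C$, each component of $h_\mu^C(\phi)-h_\mu(\phi)$ is a finite sum of terms $q^aG_2^bf$ with $a\in\Q$ and $b\in\Z_{\ge0}$. Here $f$ has depth at most $r-1$, and it is mock modular if $\eps=1$ and false modular if $\eps=-1$.
\end{enumerate}
\end{theorem}

\Proof We use induction on $r$, the case $r=0$ being trivial.

(i) Proposition \ref{prop:modular} and (J3) give the first two properties of a completion. For the third, note that
\[
e(mx_1^2/t)=\exp\big(-(\tpi)^2m\widehat G_2x_1^2\big)\exp\big((\tpi)^2mG_2x_1^2\big).
\]
By Lemma \ref{lem:laurent}, the residues of $e(mx_1^2/t)\phi_{\mathcal W}$ and $x_1e(mx_1^2/t)\phi_{\mathcal W}$ are polynomials in $\widehat G_2$ whose coefficients are Jacobi forms of rank $r-1$. There are finitely many directions, and finitely many classes of $(s_0,u_0)$ modulo $\Z^2$ in each. By (J1), replacing $s_0$ by $s_0+1$ multiplies $\phi_{\mathcal W}$ by the root of unity $e(-2mu_0)$. The sum over $s_0$ in \eqref{eq:anomaly} therefore splits into finitely many unary theta series. Those of weight $\frac12$ come with $t^{-3/2}$, and those of weight $\frac32$ with $t^{-1/2}$. The induction hypothesis finishes (i).

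(ii) The numbers $\kappa_C(\mu)$ sum to $1$, and any two chambers are joined by a finite chain of adjacent ones. So it suffices to treat $h_\mu^C-h_\mu^{C'}$ for chambers with a common facet in $s_1=s_0$. Shift the contour in $x_1$ across the facet, at a generic value of $s'$. The difference is
\[
\pm\tpi\sum_{u_0\bmod1}e(-u_0\la\mu,\nu\ra)\,q^{-mn^2}\,h_{\mu'}^{C''}\Big(\Res_{x_1=0}e(-2mnx_1)\phi_{\mathcal W}\Big),
\]
where $C''$ is the chamber containing $s'$. By Lemma \ref{lem:laurent}, the residue is a polynomial in $G_2$ whose coefficients are Jacobi forms of rank $r-1$. Now apply (i) and (ii) in rank $r-1$. \Qed

\section{Applications}\label{sec:apps}

\subsection{Heisenberg cosets}

Return to the setting of Section \ref{sec:chars} and assume that the level is definite on $\Lambda_\R$. We use it to identify $\h$ with $\h^*$. If $M$ is bounded on some $O$, the positive modes of $\h$ preserve charges and act locally nilpotently. Hence $M=\bigoplus_\mu F_\mu\otimes M^\mu$, and
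\begin{equation}\label{eq:fock}
\ch M=\eta^{-r}\sum_\mu q^{Q(\mu)}e(\la\mu,z\ra)\,\ch M^\mu .
\end{equation}
Here $\ch M^\mu$ is formed with the Virasoro vector of the commutant $K$, of central charge $\mathbf c-r$.

\begin{theorem}\label{thm:general}
Let $M$ be bounded on $O$. Then part (ii) of Theorem \ref{thm:main} holds for $M$ and every $\mu$. If $-\mu\in O$, then $\eta^{-r}\ch M^\mu$ itself has weight $-r/2$ and depth at most $r$. It is mock modular at positive level and false modular at negative level.
\end{theorem}

\Proof Write $Z=\sum_I\partial_z^I\phi_I$ as in Theorem \ref{thm:mero}. This function is periodic under $L$, so $\ch M^\mu=0$ unless $\mu\in L^*$. For every chamber $C$,
\[
h_\mu^C(Z)=\sum_I(\tpi\mu)^I\,h_\mu^C(\phi_I).
\]
By Theorem \ref{thm:theta}, $f:=\sum_C\kappa_C(\mu)h_\mu^C(Z)$ has weight $-r/2$ and depth at most $r$. By the same theorem, each $h_\mu^C(Z)-f$ is a finite sum of terms $q^{a_i}G_2^{b_i}f_i$ of the required kind.

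If $C$ meets $O$, then $h_\mu^C(Z)=\eta^{-r}\ch M^\mu$ by \eqref{eq:fock} and Theorem \ref{thm:mero}(i). This proves the first assertion. If $-\mu\in O$, every chamber with $\kappa_C(\mu)\ne0$ meets $O$, and so $f=\eta^{-r}\ch M^\mu$. \Qed

Since $V$ and its irreducible ordinary modules are bounded on a neighborhood of $0$, Theorem \ref{thm:main} follows.

\subsection{Examples}

\subsubsection*{Example 1: String functions of affine Lie algebras}

Let $\mathfrak g$ be a simple Lie algebra with Cartan subalgebra $\h$, and let $\Lambda$ be the coroot lattice. For the simple affine vertex algebra $L_k(\mathfrak g)$, the level is $k$ times a positive definite form. A highest weight module is bounded on the set of small $s$ with $\alpha(s)<0$ for all positive roots $\alpha$. Its string functions, in the usual normalization up to a power of $q$, are the functions $\eta^{-r}\ch M^\mu$.

\begin{corollary}
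Suppose that $k\in\Q\setminus\{0\}$ is noncritical and $L_k(\mathfrak g)$ is quasi-lisse. The character of its parafermion algebra is $\eta^r$ times a form of weight $-r/2$ and depth at most $r=\operatorname{rank}\mathfrak g$. This form is mock modular for $k>0$ and false modular for $k<0$. The string functions of all highest weight $L_k(\mathfrak g)$-modules are as in Theorem \ref{thm:main}(ii).
\end{corollary}

The hypothesis holds at every nonzero admissible level \cite{Ara}. This extends to all types the appearance of mock and false theta functions found for $\mathfrak{sl}_2$ in \cite{SW,BM}. It also holds at the non-admissible levels $k=-h^\vee/6-1$ for $D_4$, $E_6$, $E_7$, and $E_8$ \cite{AM}.

\subsubsection*{Example 2: Free fields and Schur indices}

Let $V$ be generated by $m$ pairs of charged free fermions and $n$ pairs of $\beta\gamma$ bosons, all of weight $\half$. Then $X_V=\C^{2n}$ is symplectic, and the total charge current has level $m-n$. The spaces $V^\mu$ give the level one characters of type $\mathfrak{sl}(m|n)$ of \cite{KW2}. Theorem \ref{thm:main} recovers their mock modularity for $m>n$ \cite{BF} and their false theta behavior for $m<n$ \cite{BCR}. For $(m,n)=(0,1)$, the commutant is the singlet algebra of central charge $-2$.

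More generally, the flavored Schur index of a four-dimensional $N=2$ superconformal field theory is the Jacobi character of a vertex operator superalgebra, which is expected to be quasi-lisse and has negative flavor levels \cite{BR}. Whenever this algebra is quasi-lisse, Theorem \ref{thm:mero} shows that the index is a sum of derivatives of meromorphic Jacobi forms. Its flavor-neutral part is then a false modular form by Theorem \ref{thm:main}.

\end{document}
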